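\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\Hyp{\mathsf{H}}
\def\Diff{\mathrm{Diff}}
\def\BDiff{\mathrm{BDiff}}
\def\MT{\mathrm{MTSpin}(5)}
\def\KSp{\mathrm{KSp}}
\def\GW{\mathrm{GW}}
\def\K{\mathrm{K}}
\def\GL{\mathrm{GL}}
\def\Aut{\mathrm{Aut}}
\def\Proj{\mathrm{Proj}}
\def\cl{\mathrm{cl}}
\def\hq{/\!\!/}
\def\colim{\mathop{\mathrm{colim}}}
\def\hocolim{\mathop{\mathrm{hocolim}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Mumford conjecture in dimension five]{The b-principle for submersions: Mumford conjecture in dimension five}
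\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57R90; Secondary: 55R40, 57S05, 19G38}

\begin{document}

\begin{abstract}
We determine the stable cohomology of diffeomorphism groups of simply connected spin $5$-manifolds, where stabilization is by connected sum with $S^2\times S^3$. Rationally it is the exterior algebra on the Miller--Morita--Mumford classes $\kappa_{p_1^ap_2^b}$ with $b\ge 1$. Integrally, the stable moduli space of $\#^g(S^2\times S^3)$ is the homotopy fiber of a map from the Madsen--Tillmann space to the delooping of the symplectic $K$-theory of the integers.

The disjunction arguments used in high odd dimensions are not available in dimension five. We replace them by a nilpotence property of surgeries, which holds in all dimensions.
\end{abstract}
\maketitle

\section{Introduction}

A proper submersion $E\to B$ with $\dim E-\dim B=d$ is a smooth fiber bundle with closed $d$-dimensional fibers. The Pontryagin--Thom construction turns it into a \emph{stable formal submersion}, which in the oriented case is a map $B\to\Omega^\infty\mathrm{MTSO}(d)$. For most differential relations the passage from solutions to stable formal solutions is a group completion of moduli spaces. This is the \emph{b-principle} of Sadykov \cite{Sa}. Submersions of positive dimension are the main exception, and for them one would like to know exactly how far the comparison map $\alpha$, the Madsen--Tillmann map, is from an equivalence.

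For $d=2$ the answer is the theorem of Madsen and Weiss \cite{MW}: on surfaces of large genus, $\alpha$ is a homology equivalence in a range. Its rational form, the Mumford conjecture, is derived in \cite{Sa} from a weak b-principle. Galatius and Randal-Williams \cite{GRW1,GRW3} proved a stable version of the Madsen--Weiss theorem in all even dimensions. In odd dimensions the same statement is false, since Ebert \cite{Eb} showed that the classes associated with the Hirzebruch polynomials $L_k$ vanish on every bundle of closed oriented odd-dimensional manifolds.

We settle the case of simply connected spin manifolds of dimension $5$. Put $W_g=\#^g(S^2\times S^3)$, and let $\Diff(M,D^5)$ be the group of diffeomorphisms of $M$ that fix a disc. Integration along the fiber assigns to $c\in H^{j}(\mathrm{BSO}(5);\Q)$ the Miller--Morita--Mumford class $\kappa_c$ of degree $j-5$. Recall that $H^*(\mathrm{BSO}(5);\Q)=\Q[p_1,p_2]$.

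\begin{theorem}\label{th:Q}
For every closed simply connected spin $5$-manifold $M$,
\[
\lim_g H^*(\BDiff(M\#W_g,D^5);\Q)\ =\ \Lambda[\,\kappa_{p_1^ap_2^b}\mid a\ge0,\ b\ge1\,].
\]
\end{theorem}

The generators have degrees $4a+8b-5=3,7,11,11,15,15,\dots$. Thus the relations $\kappa_{L_k}=0$ are the only stable relations, and there are no other stable classes.

To state the integral result, let $\KSp$ denote the Grothendieck--Witt spectrum of skew-symmetric forms over $\Z$. It satisfies $\Omega^\infty\KSp\simeq\Z\times B\mathrm{Sp}_\infty(\Z)^+$, see \cite{CDH2,HS}.

\begin{theorem}\label{th:Z}
There is a homotopy fiber sequence
\[
\Z\times\big(\hocolim_g\BDiff(W_g,D^5)\big)^+\xrightarrow{\ \alpha\ }\Omega^\infty\MT\xrightarrow{\ \omega\ }\Omega^{\infty-1}\KSp .
\]
In particular the homotopy fiber of $\alpha$ is $\Z\times B\mathrm{Sp}_\infty(\Z)^+$. Moreover, for $M$ as in Theorem~\ref{th:Q}, the subgroups of $\Diff(M\#W_g,D^5)$ that act trivially on the torsion of $H_2$ have the same stable integral homology as the groups $\Diff(W_g,D^5)$.
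\end{theorem}

The following is the counterpart of \cite[Theorem 1.3]{Sa}, which says that for surfaces there is no obstruction. In it we translate $\alpha$ into the base component.

\begin{corollary}\label{c:bord}
An oriented bordism class of $\Omega^\infty_0\MT$ comes from $\BDiff(W_g,D^5)$ for some $g$ if and only if it has a representative $f$ such that $\omega\circ f$ is null-homotopic.
\end{corollary}

\begin{remark}
All statements concern the limit $g\to\infty$; we do not prove a stable range. Non-spin manifolds are not treated.
\end{remark}

The main geometric ingredient takes the place of the Harer stability theorem, and it is not specific to dimension five.

\begin{theorem}\label{th:handle}
Let $p,q\ge2$. Let $N'$ be a compact connected $(p+q)$-manifold with non-empty boundary, and let $N=N'\natural(S^p\times D^q)$. Then the inclusion $N'\subset N$ induces an isomorphism
\[
\colim_g H_*\BDiff_\partial(N'\#g(S^p\times S^q))\longrightarrow\colim_g H_*\BDiff_\partial(N\#g(S^p\times S^q)).
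\]
\end{theorem}

The usual approach to such a statement is to make cocores of handles disjoint. For $(p,q)=(2,3)$ the cocores have codimension two and meet along links, which may be knotted. We do not separate them. Instead we show that the difference of two surgery operations acts nilpotently on homology.

In \S\ref{s:null} we classify null-bordisms with torsion free homology, and in \S\ref{s:handle} we prove Theorem~\ref{th:handle}. In \S\ref{s:lag} we build a simplicial groupoid of Lagrangian correspondences and identify its realization with a double delooping of $\KSp$. Next we remove torsion from the cobordism category (\S\ref{s:clean}) and construct $\omega$ (\S\ref{s:obs}). Manifolds with torsion are treated in \S\ref{s:tors}. The proofs of Theorems~\ref{th:Q} and \ref{th:Z} are completed in \S\ref{s:proof}.

Let us compare with earlier work in dimension $2n+1$. For $n\ge4$, Perlmutter \cite{Pe} proved homological stability for $\#^g(S^n\times S^{n+1})$, and Botvinnik and Perlmutter \cite{BP} found the stable homology of handlebodies. Lobo Fernandes \cite{Lo} extended the latter to triads with $n\ge3$. For $n\ge4$, $n\neq7$, Hebestreit and Perlmutter \cite{HP} proved that a stable moduli space of highly connected manifolds has the homology of an infinite loop space, without determining its homotopy type. Ebert and Reinhold \cite{ER} computed the stable rational cohomology for $\#^g(S^n\times S^{n+1})$ in degrees at most $n-3$. None of these results gives information when $n=2$.

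The idea of recording Lagrangians in a cobordism category is from \cite{HP}, and the parallel between cobordism categories and hermitian $K$-theory is developed in \cite{CDH2,HS}. For $p=q$, Theorem~\ref{th:handle} is a case of the stable homological stability of \cite{GRW3}; its algebraic model is Quillen's theorem on affine groups \cite{Qu}. Our proof of it is modeled on the alternating sums in the theory of finite type invariants.

\section{Null-bordisms}\label{s:null}

Homology is integral unless stated otherwise, and simply connected spaces are connected. Monoids, actions and simplicial spaces are understood up to coherent homotopy. We write $X\hq G$ for the homotopy orbit space.

A \emph{lattice} is a finitely generated free abelian group $H$ with an even unimodular symmetric form. A \emph{Lagrangian} is a direct summand $L$ with $L=L^\perp$. We write $\Hyp(F)=F\oplus F^*$ for the hyperbolic lattice. Since the form is even, every pair $(H,L)$ is isomorphic to $(\Hyp(L),L)$.

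Let $P$ be a closed simply connected spin $4$-manifold. By a \emph{null-bordism} of $P$ we mean a compact simply connected spin $5$-manifold $N$ with $\partial N=P$. The groups $H_2(N)$ and $H_2(N,P)\cong H^3(N)$ have isomorphic torsion. We say that $N$ is \emph{free} if this torsion vanishes. In this case there is a split exact sequence
\begin{equation}\label{eq:split}
0\to H_2(P)/L\to H_2(N)\to H_2(N,P)\to0,
\end{equation}
where $L$ is a Lagrangian. The rank of $H_2(N,P)$ is the \emph{genus} of $N$.

We use two classification theorems. By Smale \cite{Sm}, a closed simply connected spin $5$-manifold with torsion free $H_2$ is diffeomorphic to some $W_n$. By Kreck \cite{Kr}, h-cobordisms between two closed simply connected $4$-manifolds, up to diffeomorphism relative to the boundary, correspond bijectively to isometries of the intersection forms. In particular, such h-cobordisms are invertible under gluing.

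\begin{lemma}\label{l:class}
Let $L\subset H_2(P)$ be a Lagrangian of rank $k$, and let $g\ge0$. Up to diffeomorphism relative to $P$, there is exactly one free null-bordism with Lagrangian $L$ and genus $g$. It is $N_L\#W_g$, where $N_L$ is the union of $\natural^k(S^2\times D^3)$ and an h-cobordism.
\end{lemma}

\begin{proof}
To construct $N_L$, choose an isometry $H_2(\#^k(S^2\times S^2))\to H_2(P)$ that takes the span of the belt spheres to $L$, and realize it by an h-cobordism.

Let $N$ and $N'$ be two free null-bordisms with invariants $(L,g)$, and put $M=N\cup_P-N'$. Splittings of (\ref{eq:split}) give
\[
H_2(M)=H_2(P)/L\oplus\Z\{x_1,\dots,x_g\}\oplus\Z\{x'_1,\dots,x'_g\}.
\]
Attach $3$-handles to $M\times[0,1]$ along disjoint spheres in the classes $x_i-x_i'$. These classes are part of a basis. Hence the new boundary component is simply connected and spin, with second homology $H_2(M)/\langle x_i-x_i'\rangle$. So it is $W_{k+g}$, and we fill it with $\natural^{k+g}(S^2\times D^4)$.

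We obtain a simply connected $6$-manifold $V$ with boundary $M$ such that $H_2(N)\to H_2(V)\leftarrow H_2(N')$ are isomorphisms. By duality $H_*(V,N)$ is free and concentrated in degree $3$. It vanishes since $\chi(V)=1+k=\chi(N)$. The relative h-cobordism theorem completes the proof.
\end{proof}

Thus the moduli space of free null-bordisms with Lagrangian $L$ is
\[
\F(P,L)=\coprod_{g\ge0}\BDiff_\partial(N_L\#W_g).
\]
Under boundary connected sum, $\M=\F(S^4,0)=\coprod_g\BDiff(W_g,D^5)$ is a homotopy commutative monoid. It acts on $\F(P,L)$ once a disc in $P$ is chosen.

\section{Trivial handles}\label{s:handle}

Let $N'\subset N$ be as in Theorem~\ref{th:handle}. Put $d=p+q$ and $N_g=N\#g(S^p\times S^q)$. Gluing a cobordism to the boundary induces a map of classifying spaces, which we denote by the same letter as the cobordism. Let $\sigma$ be a cylinder with a summand $S^p\times S^q$, that is, a cylinder surgered along an unknotted sphere. Up to homotopy, $\sigma$ commutes with all the gluing maps below.

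Let $s$ be the cobordism from $\partial N'$ to $\partial N$ given by the trivial $p$-handle, and let $t$ be $s$ read backwards. The belt sphere $S\subset\partial N$ is a framed $(q-1)$-sphere, and it bounds a framed disc in $N$, the cocore. The composition $ts$ is the cylinder on $\partial N'$ surgered along the attaching sphere, so $ts=\sigma$. The composition $\tau=st$ is the cylinder on $\partial N$ surgered along $S$. Both $\sigma$ and $\tau$ map $\BDiff_\partial(N_g)$ to $\BDiff_\partial(N_{g+1})$.

\begin{lemma}\label{l:nil}
For $m=(d-2)(i+1)$, the homomorphism $(\sigma-\tau)^m$ vanishes on $H_i\BDiff_\partial(N_g)$.
\end{lemma}

\begin{proof}
We take $G=\Diff_\partial(N_g)$ to fix a collar of the boundary. An \emph{unknot} is an embedding $S^{q-1}\times D^{p+1}\to N_g$ obtained by shrinking $S$ along the cocore into a small ball and then moving the ball by an isotopy. An \emph{unlink} is a family of unknots in disjoint balls. For $U\subset\{1,\dots,m\}$, let $E_U$ be the path component of unlinks in the space of embeddings of $U\times S^{q-1}\times D^{p+1}$ in the interior of $N_g$. An unlink can be moved into the collar, so $G$ acts on $E_U$. Forgetting components of links makes $E_\bullet$ an $m$-cube.

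We first estimate how cartesian the face spanned by the subsets of $U$ is. In each direction, the forgetful map of cubes has a section up to homotopy: push the link off a collar and add an unknot in that collar. So if we take homotopy fibers in one direction after another, we get cubes of connected spaces at every stage. It follows that the total fiber $\Phi_U$ is connected, and that the face is $k$-cartesian if and only if $\Phi_U$ is $(k-1)$-connected.

Now $\Phi_U$ is a component of the total fiber of the cube of full embedding spaces. By the multiple disjunction theorem of Goodwillie and Klein \cite[Theorem B]{GK}, for $r\ge2$ manifolds of handle dimension $q-1$ in dimension $d\geq4$ that cube is $(3-d+r(d-q-1))$-cartesian. Since $d-q-1=p-1\ge1$, our face is $k(U)$-cartesian, where
\[
k(U)=\max(1,\,|U|+3-d)\ \ge\ |U|/(d-2).
\]
The function $k$ is monotone. By the dual Blakers--Massey theorem \cite[Theorem 2.6]{Go}, the cube $E_\bullet$ is $k$-cocartesian, where $k$ is the minimum of $m-1+\sum k(U_j)$ over all partitions $\{U_j\}$ of $\{1,\dots,m\}$. Hence it is $(m+i)$-cocartesian, and so is the cube $E_\bullet\hq G$. For chain complexes the total fiber is the $m$-fold desuspension of the total cofiber. Therefore
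\begin{equation}\label{eq:tfib}
H_i\big(\text{total fiber of } C_*(E_\bullet\hq G)\big)=0.
\end{equation}

Divide the collar into $m$ layers. In each layer fix two framed spheres: an unknot and the parallel copy of $S$. A choice of one of the two for each index in $U$ gives a link in $E_U$, because the copies of $S$ can be shrunk along the cocore one at a time, starting from the innermost. These links are fixed by $G$. So they define a map of cubes
\[
j\colon BG\times\{0,1\}^U\longrightarrow E_U\hq G .
\]
On chains, the total fiber of the source is $C_*(BG)$, included in the initial vertex by $x\mapsto\sum_\varepsilon(-1)^{|\varepsilon|}\,x\times\varepsilon$. Here $\varepsilon\in\{0,1\}^m$, and $|\varepsilon|$ counts the copies of $S$. By (\ref{eq:tfib}), for $x\in H_i(BG)$ we get
\[
\sum_\varepsilon(-1)^{|\varepsilon|}j_*(x\times\varepsilon)=0\quad\text{in } H_i(E_{\{1,\dots,m\}}\hq G).
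\]
Surgery along the link is a map $E_{\{1,\dots,m\}}\hq G\to\BDiff_\partial(N_{g+m})$. Its composition with $j$ on $BG\times\varepsilon$ is $\tau^{|\varepsilon|}\sigma^{m-|\varepsilon|}$. Thus $(\sigma-\tau)^mx=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:handle}]
In the colimit $\sigma$ is invertible. It commutes with $\tau$, and $\sigma-\tau$ is nilpotent on $H_i$. Hence both $ts=\sigma$ and $st=\tau$ are invertible, and so is $s$.
\end{proof}

We return to dimension five, where $\sigma$ is the action of $W_1\in\M$. A map of $\M$-spaces is a \emph{stable homology equivalence} if it induces an isomorphism on $H_*(-)[\sigma^{-1}]$.

\begin{lemma}\label{l:module}
Let $\F$ be an $\M$-space with a function $\pi_0\F\to\Z$ that is increased by $1$ under $\sigma$, and let $x\in\F$. The orbit map $\M\to\F$ of $x$ is a stable homology equivalence if and only if $\F\hq\M$ is acyclic.
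\end{lemma}

\begin{proof}
Take coefficients in an arbitrary field $k$. Put $R=H_*(\M)[\sigma^{-1}]$ and $C=H_*(\F,\M)[\sigma^{-1}]$. Since $\sigma$ is central and acts on $k$ as the identity, the bar spectral sequence has the form $\mathrm{Tor}^R(k,C)\Rightarrow\tilde H_*(\F\hq\M)$. If $C=0$, the target vanishes. Otherwise the lowest non-zero group of $C$ is a $\Z$-graded $k[\sigma^{\pm1}]$-module. Its coinvariants are non-zero, and they survive in the spectral sequence.
\end{proof}

\begin{corollary}\label{c:acyclic}
The space $\F(P,L)\hq\M$ is acyclic.
\end{corollary}

\begin{proof}
The orbit map of $N_L$ attaches $k$ trivial $2$-handles and then an invertible cobordism. Apply Theorem~\ref{th:handle} and Lemma~\ref{l:module}.
\end{proof}

\section{Lagrangian correspondences}\label{s:lag}

A \emph{$p$-chain} is a sequence $x=(H_0,L_1,H_1,\dots,L_p,H_p)$ of lattices $H_k$ and Lagrangians $L_k\subset(-H_{k-1})\oplus H_k$. For $i<j$ put
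\[
Q_{ij}=(H_i\oplus\dots\oplus H_j)\big/\langle u-v\mid (u,v)\in L_k,\ i<k\le j\rangle,
\]
and write $Q_{ij}/H_i$ for the quotient by the image of $H_i$.

\begin{definition}
A chain is \emph{clean} if all the groups $Q_{ij}$ and $Q_{ij}/H_i$ are torsion free. The groupoid of clean $p$-chains, which is symmetric monoidal under direct sum, is denoted by $\LL_p$.
\end{definition}

The constant chain on a lattice, in which all $L_k$ are diagonals, is clean. Here are further examples. A \emph{bar} $\beta$ in $[p]=\{0,\dots,p\}$ is a non-empty interval $[a,b]\subset[p]$ with a sign at $a$ if $a>0$, and a sign at $b$ if $b<p$. Let $\Proj$ be the groupoid of finitely generated free abelian groups. For $F\in\Proj$, the chain $F\otimes\beta$ is constant on $\Hyp(F)$ over $[a,b]$ and zero elsewhere. Each of $L_a$ and $L_{b+1}$, when present, is $F$ or $F^*$ according as the sign is $+$ or $-$. This chain is clean. Changing all signs is an involution $\beta\mapsto\bar\beta$ whose only fixed bar is $o=[0,p]$, and $F^*\otimes\bar\beta\cong F\otimes\beta$ canonically.

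The next statement is an integral and hermitian form of the interval decomposition of zigzag modules, compare \cite{CS}.

\begin{proposition}\label{p:bars}
Let $\beta$ run over representatives of the free orbits of bars. The direct sum functor
\[
\LL_0\times\prod_\beta\Proj\longrightarrow\LL_p,\qquad (H,(F_\beta))\mapsto H\oplus\bigoplus_\beta F_\beta\otimes\beta,
\]
is bijective on isomorphism classes and induces an equivalence of group completions.
\end{proposition}

\begin{proof}
We split off one bar at a time. Suppose that $x$ is clean and that $L_k\cap H_{k-1}=0$ for all $k\le b$. For such $k$ put $J=L_k\cap H_k$. The projection of $L_k$ to $H_k$ has finite index in $J^\perp$. Its cokernel $Q_{k-1,k}/H_{k-1}$ is torsion free, so the projection equals $J^\perp$. Hence $L_k$ is the graph of an isometry $J^\perp/J\cong H_{k-1}$.

Thus the first $b$ correspondences are encoded by a flag of isotropic summands $0=J_b\subset\dots\subset J_0$ of $H_b$, with $H_i=J_i^\perp/J_i$. Complete it to the self-dual flag
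\[
0=U_0\subset U_1\subset\dots\subset U_{2b+1}=H_b,\qquad U_j=J_{b-j},\quad U_{2b+1-j}=U_j^\perp\quad(j\le b).
\]
Put $I=L_{b+1}\cap H_b$ if $b<p$, and $I=J_0$ if $b=p$. Every $I+U_j$ is a summand of $H_b$. This is clear for $b=p$. For $b<p$ it follows from the inclusions
\[
H_b/(I+J_i)\subset Q_{i,b+1},\qquad H_b/(I+J_i^\perp)\subset Q_{i,b+1}/H_i .
\]
Let $\LL(b,j)$ be the groupoid of such chains with $I\cap U_j=0$. Then $\LL(0,0)=\LL_p$ and $\LL(b,2b+1)=\LL(b+1,0)$, while $\LL(p,p)\simeq\LL_0$. It suffices to compare $\LL(b,j)$ with $\Proj\times\LL(b,j+1)$.

Let $x\in\LL(b,j)$, and put $U=U_j$, $U'=U_{j+1}$, $F=I\cap U'$. Since $F\oplus U$ is a summand, the form gives a surjection $U^\perp\to F^*$. It has a section with isotropic image. Indeed, for $j>b$ the group $U^\perp$ is isotropic. For $j\le b$ we have $F\subset U^\perp$, and as the form is even we can correct any section by elements of $F$. So $H_b=F\oplus F^*\oplus H'$ with $F^*\subset U^\perp$ and $H'=(F\oplus F^*)^\perp$.

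Each term of the flag either contains $F$, or lies in $U$ and is orthogonal to $F^*$. Likewise it either contains $F^*$ or is orthogonal to $F$. Hence the flag respects this decomposition. If $b<p$, then the Lagrangian $L_{b+1}$ contains $F$, so it splits as well. We conclude that
\[
x\cong(F\otimes\beta)\oplus x',\qquad x'\in\LL(b,j+1).
\]
Here $\beta$ is the interval $[\,|b-j|,b\,]$. The sign at its left end is that of $b-j$, and the sign at its right end is $+$. Every free orbit of bars occurs for exactly one pair $(b,j)$.

Both $F$ and $x'$ depend functorially on $x$, since $H'=F^\perp/F$. Hence the sum functor is bijective on isomorphism classes, and
\[
\Aut(x)=\Upsilon(F)\rtimes(\GL(F)\times\Aut(x')),
\]
where $\Upsilon(F)$ consists of the isometries of $H_b$ that preserve the flag and act trivially on $F$ and $F^\perp/F$. An isometry that acts trivially on $F$ and $F^\perp/F$ has the form
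\[
y\mapsto y-\langle u,y\rangle\quad(y\in H'),\qquad \varphi\mapsto\varphi+u(\varphi)+c(\varphi)\quad(\varphi\in F^*),
\]
where $u\in F\otimes H'$, $c\in F\otimes F$ and $c+c^T=-\langle u,u\rangle$. Put $A=U^\perp\cap H'$. The isometry preserves the flag if and only if $u\in F\otimes A$ and, when $j>b$, also $c=0$.

So for fixed $x'$ the group $\Upsilon(F)$ is a covariant functor of $F$. It is a central extension of $F\otimes A$ by $\Lambda^2F$ or by $0$. By the Hochschild--Serre spectral sequence, for $n>0$ the functor $T(F)=H_n\Upsilon(F)$ is polynomial, and $T(0)=0$. For every such functor, Betley \cite[Theorem 4.2]{Be} proved that $\colim_r H_*(\GL_r(\Z);T(\Z^r))=0$. Consequently $\Proj\times\LL(b,j+1)\to\LL(b,j)$ is a homology isomorphism after inverting the class of $\Z\in\Proj$. The group completion theorem \cite{MS} finishes the proof.
\end{proof}

Let $\Theta_p$ be the set of bars together with a base point. A monotone map $f\colon[q]\to[p]$ pulls a bar $[a,b]$ back to $f^{-1}[a,b]$, with those signs that are still required. If the preimage is empty, the pullback is the base point. This makes $\Theta_\bullet$ a pointed simplicial set with involution. Composition of relations acts on the chains $F\otimes\beta$ by the same rule. In view of Proposition~\ref{p:bars}, it makes $\LL_\bullet$ a simplicial symmetric monoidal groupoid.

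\begin{proposition}\label{p:KSp}
There is an equivalence $|\LL_\bullet|\simeq\Omega^{\infty-2}\KSp$.
\end{proposition}

\begin{proof}
The monoid $\pi_0|\LL_\bullet|$ is a group, since $H\oplus-H$ is hyperbolic and therefore joined to $0$ by an edge. So we may group complete in each simplicial degree, and regard the results as connective spectra.

Let $\K$ and $\mathrm{gw}$ be the group completions of $\Proj$ and $\LL_0$. The group $C_2$ acts on $\K$ by duality. The functors $F\mapsto F\otimes\beta$ give a simplicial map $(\K\wedge\Theta_p)_{hC_2}\to\LL_p^{\mathrm{gp}}$, which on the bar $o$ is the hyperbolic map $\K_{hC_2}\to\mathrm{gw}$. By Proposition~\ref{p:bars} the resulting square is a pushout for each $p$:
\[
\LL_p^{\mathrm{gp}}\simeq\mathrm{gw}\cup_{\K_{hC_2}}(\K\wedge\Theta_p)_{hC_2}.
\]
The non-degenerate simplices of $\Theta_\bullet$ are two vertices, four edges (the bars $[0,0]$ and $[1,1]$ in $[1]$) and four triangles (the bars $[1,1]$ in $[2]$). They form the suspension of the boundary of a square with the antipodal involution. In other words $|\Theta_\bullet|=S^{2\epsilon}$, where $\epsilon$ is the sign representation. Hence $|\LL_\bullet|$ is the infinite loop space of
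\begin{equation}\label{eq:pushout}
\mathrm{gw}\cup_{\K_{hC_2}}(\K\wedge S^{2\epsilon})_{hC_2}.
\end{equation}

We now quote three facts about the genuine quadratic Poincar\'e structure $\Psi$ on perfect complexes over $\Z$.
\begin{itemize}
\item The natural map $\mathrm{gw}\to\GW(\Psi)$ is a connective cover \cite[Theorem A]{HS}. By naturality it is compatible with the hyperbolic maps.
\item There is a genuine $C_2$-spectrum $\mathrm{KR}(\Psi)$ with underlying spectrum $\K$ and fixed points $\GW(\Psi)$, for which the map from homotopy orbits to fixed points is the hyperbolic map. It satisfies $\mathrm{KR}(\Psi^{[-1]})\simeq S^{\epsilon-1}\wedge\mathrm{KR}(\Psi)$, see \cite[\S4]{CDH2}.
\item The shift $\Psi^{[-2]}$ is equivalent to the genuine even structure for skew-symmetric forms \cite{CDH1}. Over $\Z$ all skew-symmetric forms are even, so $\GW(\Psi^{[-2]})=\KSp$.
\end{itemize}
Since $S^{2\epsilon}$ is obtained from $S^0$ by attaching free cells, the first two facts show that (\ref{eq:pushout}) is the connective cover of $(S^{2\epsilon}\wedge\mathrm{KR}(\Psi))^{C_2}\simeq\Sigma^2\GW(\Psi^{[-2]})$. By the third, this spectrum is $\Sigma^2\KSp$.
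\end{proof}

\section{Clean cobordisms}\label{s:clean}

Let $\C$ be the following cobordism category. Its objects are compact simply connected spin $4$-manifolds with boundary $S^3$. Its morphisms are simply connected spin cobordisms with side boundary $S^3\times[0,1]$. On such manifolds the spaces of spin structures relative to the boundary are contractible.

After filling in $D^4\times[0,1]$, this is the category $\C^{\kappa,l}_{\theta,L}$ of \cite{GRW1} for the spin structure $\theta$, with $d=5$, $\kappa=l=1$ and $L=D^4$. The surgery theorems \cite[Theorems 3.1 and 4.1]{GRW1} apply: we have $2\kappa\le d-2$, $2(l+1)<d$ and $l\le\min(\kappa,d-\kappa-2)$, the manifold $L$ is a single $0$-handle, and $L\to\mathrm{BSpin}(5)$ is $2$-connected. Together with \cite{GMTW} and \cite[\S2]{GRW1} they give
\begin{equation}\label{eq:GRW}
B\C\simeq\Omega^{\infty-1}\MT .
\end{equation}
The free endomorphisms of $D^4$ form the monoid $\M$. The induced map $\Omega B\M\to\Omega^\infty\MT$ is the Madsen--Tillmann map $\alpha$.

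We regard the nerve $\N_\bullet$ of $\C$ as a Segal space with $\N_0=\coprod_P\BDiff_\partial(P)$. A morphism $Y\colon P\to P'$ is the same as a null-bordism of $P\cup(S^3\times[0,1])\cup P'$. If it is free, then the pairs of classes in $H_2(P)$ and $H_2(P')$ that agree in $H_2(Y)$ form a Lagrangian in $(-H_2P)\oplus H_2P'$. So a sequence of composable free morphisms determines a chain.

\begin{definition}
A morphism $Y\colon P\to P'$ is \emph{clean} if $H_2(Y)$ and $H_2(Y,P)$ are torsion free. Let $\N_p^\cl\subset\N_p$ consist of the sequences $(Y_1,\dots,Y_p)$ for which all the compositions $Y_{ij}=Y_{i+1}\cup\dots\cup Y_j$ are clean.
\end{definition}

If the $Y_k$ are free, then by (\ref{eq:split}) and the Mayer--Vietoris sequence, $H_2(Y_{ij})$ is the sum of $Q_{ij}$ and a free group. Thus \emph{a sequence lies in $\N_p^\cl$ if and only if its members are free and its chain is clean.} Composition of morphisms corresponds to composition of relations, so we have a simplicial map $\N^\cl_\bullet\to\LL_\bullet$.

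Clean morphisms are not closed under composition. Nevertheless we will see that nothing is lost by passing to $\N_\bullet^\cl$.

Fix a morphism $Y$. A \emph{cut} is a compact submanifold $A\subset Y$ of codimension zero that contains a neighborhood of the incoming end and misses the outgoing end, and whose frontier is a simply connected hypersurface, horizontal in a collar of the side boundary. We write $A<B$ if $A$ lies in the interior of $B$. By the van Kampen theorem, the region $[A,B]$ between the frontiers is then a morphism. Let $\mathcal P_p(Y)$ be the space of sequences of cuts $A_0<\dots<A_p$ with all $[A_i,A_j]$ clean.

\begin{lemma}\label{l:cuts}
The realization of the semi-simplicial space $\mathcal P_\bullet(Y)$ is weakly contractible.
\end{lemma}

\begin{proof}
Let $\mathcal P^\delta_\bullet$ be $\mathcal P_\bullet=\mathcal P_\bullet(Y)$ with the discrete topology. Let $D_{p,q}$ be the set $\mathcal P_{p+q+1}$, topologized as a subspace of $\mathcal P_p\times\mathcal P_q^\delta$. It is open there. Hence $|D_{p,\bullet}|\to\mathcal P_p$ is a Serre microfibration \cite[\S2]{GRW2}. Its fibers are contractible, since a finite subcomplex of a fiber can be coned off by a slight enlargement of $A_p$. By the same reference, $|D_{\bullet,\bullet}|\to|\mathcal P_\bullet|$ is therefore a weak equivalence. This map is linearly homotopic to one that factors through $|\mathcal P_\bullet^\delta|$. So it suffices to show that every finite subcomplex $\mathcal K\subset\mathcal P^\delta_\bullet$ is null-homotopic in $|\mathcal P_\bullet|$.

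After a perturbation, the frontiers of the vertices of $\mathcal K$ are in general position. Let $T$ be a cut parallel to the outgoing end, with $A<T$ for all vertices $A$. Remove from $T$ a collar of the side boundary, and triangulate the rest smoothly so that all these cuts give subcomplexes. Let $G$ be the $2$-skeleton. For each vertex $A$, and for $A=T$, let $A^+$ be a smooth regular neighborhood \cite{Hi} of $A\cup G$ that is horizontal near the side boundary. By choosing the larger ones first, we arrange that $A^+<B^+$ whenever $A<B$.

Each $A^+$ is a cut. Indeed, $A\cup G$ is simply connected, hence so is $[A,A^+]$. The complement in $[A,A^+]$ of $G$ and of the frontier of $A$ deforms to the frontier of $A^+$, and $G$ has codimension three.

We claim that the following regions are clean.
\begin{itemize}
\item \emph{$[A,B^+]$, if $A=B$ or $[A,B]$ is clean.} The pair $(B\cup G,B)$ has cells of dimension at most $2$, so $H_*(B^+,B)$ is free and concentrated in degree $2$. Thus passing from $B$ to $B^+$ adds a free summand to each of the two groups in the definition.
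\item \emph{$[A^+,B^+]$, if $A<B$.} Up to homotopy, the pair $(B^+,A^+)$ has only cells of dimension at least $3$, so $H_2(B^+,A^+)=0$. The second homology of $[A^+,B^+]$ relative to its whole boundary is a quotient of this group. So it vanishes, and $[A^+,B^+]$ is free.
\end{itemize}
Consequently, for each simplex $A_0<\dots<A_p$ of $\mathcal K$, the sequences
\[
A_0<\dots<A_k<A_k^+<\dots<A_p^+\qquad\text{and}\qquad A_0^+<\dots<A_p^+<T^+
\]
are simplices of $\mathcal P_\bullet$. The first ones form a homotopy from the inclusion of $\mathcal K$ to the map $A\mapsto A^+$. The second ones contract this map to $T^+$.
\end{proof}

\begin{proposition}\label{p:clean}
The inclusion $|\N^\cl_\bullet|\to|\N_\bullet|=B\C$ is an equivalence.
\end{proposition}

\begin{proof}
Let $Z_\bullet$ be $\N^\cl_\bullet$ or $\N_\bullet$. Let $Z_{p,q}$ be the subspace of
\[
\N([q]^{op}*[p]*[q])=\N_{p+2q+2}
\]
on which the middle $p$-simplex lies in $Z_p$. The homotopy fibers of $|Z_{p,\bullet}|\to Z_p$ are contractible. Indeed, by the Segal condition they are realizations of products of the nerves of an over-category and an under-category. Hence $|Z_{\bullet,\bullet}|\simeq|Z_\bullet|$.

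Now consider $|Z_{\bullet,q}|\to\N_{2q+1}$, and a point of the target with innermost morphism $Y$. The homotopy fiber over it is the realization of the space of factorizations of $Y$ whose inner part lies in $Z_\bullet$. For $Z=\N$ this is the nerve of a category with an initial object. For $Z=\N^\cl$ it is $\mathcal P_\bullet(Y)$. In both cases the realization is contractible. So the inclusion is an equivalence on $|Z_{\bullet,q}|$ for every $q$.
\end{proof}

\section{The obstruction to the b-principle}\label{s:obs}

\begin{proposition}\label{p:fib}
The maps $B\M\to|\N^\cl_\bullet|\to|\LL_\bullet|$ form a homotopy fiber sequence.
\end{proposition}

\begin{proof}
Morphisms and correspondences preserve the signature, so we may keep only the objects and lattices of signature zero. Such a lattice is hyperbolic, and therefore $\N_0\to\LL_0$ is surjective on $\pi_0$. Put
\[
\Lambda_p=\LL_p\times_{\LL_0^{p+1}}\N_0^{p+1}.
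\]
A point of $\Lambda_p$ consists of objects $P_0,\dots,P_p$ and a clean chain on the lattices $H_2(P_k)$.

The map $|\Lambda_\bullet|\to|\LL_\bullet|$ is an equivalence. To see this, write $\LL_\bullet$ as a homotopy colimit of simplices. The pullback of $\Lambda_\bullet$ to a simplex is the join of the \v{C}ech nerves of the fibers of $\N_0\to\LL_0$ over its vertices. These fibers are non-empty, so the join has contractible realization.

Boundary connected sum makes $\N_\bullet$ a simplicial monoid. Through it the simplicial monoid $p\mapsto\M^p$, which is the nerve of $\M$, acts on $\N^\cl_\bullet$. The action changes neither the objects nor the Lagrangians, so it is an action over $\Lambda_\bullet$. By the description of $\N_p^\cl$ in \S\ref{s:clean}, the homotopy fiber of $\N^\cl_p\to\Lambda_p$ is the product
\[
\prod_{k=1}^p\F\big(P_{k-1}\cup(S^3\times[0,1])\cup P_k,\ L_k\big),
\]
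on which $\M^p$ acts factorwise. By Corollary~\ref{c:acyclic}, the map $\N^\cl_p\hq\M^p\to\Lambda_p$ has acyclic homotopy fibers. Equivalently, it is a homology isomorphism for all local coefficients on the target. This property passes to realizations, so
\begin{equation}\label{eq:acyc}
|\N^\cl_\bullet|\hq B\M\longrightarrow|\Lambda_\bullet|
\end{equation}
is an acyclic map.

The monoid $B\M$ is connected. Hence $B\M\to|\N_\bullet^\cl|\to|\N_\bullet^\cl|\hq B\M$ is a homotopy fiber sequence, and the second map is surjective on fundamental groups. These groups are abelian by (\ref{eq:GRW}) and Proposition~\ref{p:clean}. An acyclic map whose source has abelian fundamental groups is an equivalence, and so (\ref{eq:acyc}) is one.
\end{proof}

We define $\omega$ by looping the composition
\[
\Omega^{\infty-1}\MT\simeq B\C\simeq|\N^\cl_\bullet|\longrightarrow|\LL_\bullet|\simeq\Omega^{\infty-2}\KSp .
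\]

\section{Manifolds with torsion}\label{s:tors}

Let $M$ be a closed simply connected spin $5$-manifold, and let $T$ be the torsion subgroup of $H_2(M)$. The linking form $b\colon T\times T\to\Q/\Z$ is non-singular. It is alternating because $M$ is spin \cite{Ba}. Let $\M_T$ be the moduli space of null-bordisms $N$ of $S^4$ equipped with an isometry from $(T,b)$ to the torsion subgroup of $H_2(N)$. It is an $\M$-space, graded by the rank of $H_2$.

\begin{proposition}\label{p:tors}
The space $\M_T\hq\M$ is acyclic.
\end{proposition}

\begin{proof}
Choose generators $x_1,\dots,x_r$ of $T$. Fix a family of unlinks of $r$ circles in $S^4$, parametrized by $t\in(0,1)$ and disjoint for distinct $t$. We frame the circles so that the framings extend over spanning discs. A \emph{system} in $N$ consists of a parameter $t$ and $r$ disjoint framed $2$-discs that bound the corresponding framed circles and represent $x_1,\dots,x_r\in H_2(N,\partial N)=H_2(N)$. Systems exist since $N$ is simply connected and spin.

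Consider the semi-simplicial space of tuples of disjoint systems with $t_0<\dots<t_p$. By general position, for any finite set of systems there is a system with larger $t$ that is disjoint from all of them. So the realization is weakly contractible \cite[Theorem 6.2]{GRW1}. Let $X_p$ be the moduli space of points of $\M_T$ together with such a $(p+1)$-tuple. Then $|X_\bullet|\simeq\M_T$ as $\M$-spaces.

Put $m=r(p+1)$. Removing neighborhoods of the $m$ discs turns $N$ into a null-bordism $N'$ of $P=\#^m(S^2\times S^2)$. It is free, because $H_2(N',P)=H_2(N)/T$. The lattice $H_2(P)$ has a hyperbolic basis of longitudes $\ell_a$ and meridians $\mu_a$, and $N$ is recovered by attaching $3$-handles along the meridians. The longitude $\ell_a$ maps to the class $y_a\in\{x_1,\dots,x_r\}$ of the $a$-th disc.

Conversely, attach these handles to an arbitrary free null-bordism with Lagrangian $L$. The longitudes become torsion classes exactly when $L\otimes\Q$ is the graph of a skew-symmetric rational matrix $\lambda$, regarded as a map from longitudes to meridians. In this case $\lambda$ is their matrix of rational linking numbers, with a suitable sign convention. The torsion subgroup is then $\Z^m/\{v\mid\lambda v\in\Z^m\}$, with linking form $\lambda$ modulo $\Z$. As $b$ is non-singular, the rule $\ell_a\mapsto y_a$ defines an isometry from this group to $T$ if and only if
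\[
\lambda_{aa'}\equiv b(y_a,y_{a'})\pmod\Z\qquad\text{for all }a,a' .
\]
Let $\Sigma_p$ be the set of skew-symmetric matrices that satisfy these congruences. We have shown that $X_p\simeq\coprod_{\lambda\in\Sigma_p}\F(P,L_\lambda)$. The face maps act on $\Sigma_\bullet$ by deleting rows and columns. By Corollary~\ref{c:acyclic}, the map $\M_T\hq\M\simeq|X_\bullet\hq\M|\to|\Sigma_\bullet|$ is a homology isomorphism.

Finally, since $b$ is alternating, the matrix $b(x_i,x_j)$ has a skew-symmetric rational lift. Adjoining $r$ new rows and columns, with entries taken from this lift, defines an extra degeneracy on $\Sigma_\bullet$. So $|\Sigma_\bullet|$ is contractible.
\end{proof}

\section{Proof of the Mumford conjecture in dimension five}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{th:Z}]
By the group completion theorem \cite{MS}, the space $\Omega B\M$ is $\Z\times(\hocolim_g\BDiff(W_g,D^5))^+$. The fiber sequence is now obtained by looping that of Proposition~\ref{p:fib}.

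By Proposition~\ref{p:tors} and Lemma~\ref{l:module}, connected sum with $M$ is a stable homology equivalence $\M\to\M_T$. The component of $\M_T$ that contains $M\#W_g$ is the classifying space of the subgroup of $\Diff(M\#W_g,D^5)$ acting trivially on $T$. This proves the last statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:bord}]
The condition is necessary by Theorem~\ref{th:Z}. If $\omega\circ f$ is null-homotopic, then $f$ lifts to $\Omega B\M$. After changing the null-homotopy we may assume that it lifts to the base component. This component has the same homology as $\hocolim_g\BDiff(W_g,D^5)$, and hence the same oriented bordism groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Q}]
Let $X$ be the base component of $\Omega B\M$. We compute its rational homotopy groups from Theorem~\ref{th:Z}. We have
\[
\pi_n\MT\otimes\Q=H_{n+5}(\mathrm{BSpin}(5);\Q),
\]
which for $n>0$ is non-zero only if $n=4k-5$ with $k\ge2$. By Borel \cite{Bo}, for $n>1$ the group $\pi_{n-1}\KSp\otimes\Q$ is $\Q$ in the same degrees $n=4k-5$, and is zero otherwise. Thus there are exact sequences
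\[
0\to\pi_{4k-5}X\otimes\Q\to H_{4k}(\mathrm{BSpin}(5);\Q)\xrightarrow{\ \omega_*\ }\Q\to\pi_{4k-6}X\otimes\Q\to0,
\]
and all the other rational homotopy groups of $X$ vanish.

The coefficient of $p_1^k$ in $L_k\in\Q[p_1,p_2]$ is the coefficient of $z^{2k}$ in $z/\tanh z$, which is not zero. So $L_k$ is a non-zero functional on $H_{4k}(\mathrm{BSpin}(5);\Q)$. By Ebert's theorem \cite{Eb}, the class $\kappa_{L_k}$ vanishes on every $\BDiff(W_g,D^5)$, and hence on $X$. Therefore $\ker\omega_*\subset\ker L_k$. Since $\ker\omega_*$ has codimension at most one, the two kernels coincide and $\omega_*$ is onto.

It follows that the rational homotopy of $X$ is concentrated in the degrees $4k-5$, where it is dual to $H^{4k}(\mathrm{BSpin}(5);\Q)/\Q L_k$. The monomials $p_1^ap_2^b$ with $a+2b=k$ and $b\ge1$ form a basis of this quotient. As $X$ is an H-space, $H^*(X;\Q)$ is the exterior algebra on the corresponding classes $\kappa_{p_1^ap_2^b}$. This proves the theorem for $M=S^5$.

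For general $M$, consider the restriction
\[
\lim_gH^*(\BDiff(M\#W_g,D^5);\Q)\longrightarrow\lim_gH^*(\BDiff(W_g,D^5);\Q).
\]
It preserves the classes $\kappa_c$, so it is surjective. It factors through the cohomology of the finite index subgroups that act trivially on $T$. The first factor is injective by the transfer, and the second is bijective by Theorem~\ref{th:Z}. Hence the restriction is an isomorphism.
\end{proof}

\end{document}
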